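\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\bJ}{{\mathbf J}}
\newcommand{\rx}[1]{\C(\!\langle #1\rangle\!)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
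\newtheorem{question}[theorem]{Question}
\newtheorem*{introA}{Theorem \ref{t:free}}
\newtheorem*{introB}{Theorem \ref{t:jac}}
\newtheorem*{introC}{Corollary \ref{c:curves}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Cubic threefolds and invariants of free skew fields]{Cubic threefolds and invariants\\ of finite groups on free skew fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group of automorphisms of a complex free skew field $M$. The invariant skew field $M^G$ is free if the action is linear, and in the known nonlinear examples it is assembled from algebraic curves. This paper shows that curves do not suffice. The first main result states that a generic factorization of the equation $f$ of a smooth cubic surface into three $3\times3$ linear matrices generates a free skew field of rank $12$. Permuting the factors cyclically then gives an automorphism of order three. The second main result recovers the polarized intermediate Jacobian of the cubic threefold $s^3=f$ from the invariants of this automorphism. Consequently, the invariant skew field cannot be obtained from curves and quivers by free products, matrix algebras and localization, and its isomorphism class determines the cubic surface.
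\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

One of the classical counterexamples to L\"uroth's problem is a smooth cubic threefold. Clemens and Griffiths \cite{CG} proved that it is not rational by showing that its intermediate Jacobian is not a product of Jacobians of curves. This paper finds the same obstruction in the invariant theory of freely noncommuting variables.

Let a finite group $G$ act on the free skew field $M=\rx{x_1,\dots,x_m}$. For linear actions, the invariant skew field $M^G$ is again free. This was shown for abelian groups in \cite{KPPV}, and in general by Derksen and Vol\v{c}i\v{c} \cite{DV}; see \cite{Pod} for automorphisms coming from free groups. Derksen and Vol\v{c}i\v{c} also found a nonlinear involution whose invariants are not free: they form the coproduct of a free skew field and the function field of an elliptic curve. This led them to ask which curves occur inside $M$, and whether all skew subfields of $M$ are coproducts of function fields of curves \cite[Question 5.4]{DV}. The first question was settled by Vol\v{c}i\v{c} \cite{Vol}, who showed that only the genera zero and one occur.

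Behind the second question is the expectation that curves account for all relations in a free skew field. For invariants of finite groups there is good reason to expect this. Finite extensions of finitely generated free groups are assembled from finite groups \cite{KPS}. On the side of algebras, $M^G$ is formally smooth in the sense of Cuntz and Quillen, and the standard examples of formally smooth algebras are assembled from curves and quivers \cite{CQ,KR,LB}. Let us say that a skew field \emph{comes from curves} if it can be obtained from curves and quivers by direct products, free products amalgamated over finite-dimensional semisimple algebras, passage to and from matrix algebras, and universal localization; the precise definition is in Section \ref{ss:curves}. This class contains all finite coproducts of function fields of curves. It also contains the invariants of linear actions and of the free de Jonqui\`eres involutions from \cite{DV}.

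We show that the expectation fails already for the group of order three. The action comes from matrix factorizations. Let $f(t_0,t_1,t_2,t_3)$ be a cubic form defining a smooth surface $S\subset\PP^3$. Because $f$ is central, a factorization $P_0P_1P_2=fI$ yields another one, $P_1P_2P_0=fI$. The coefficients of the factors satisfy a large system of cubic equations. Our first main result is that this system has a free generic solution.

\begin{introA}
Let $M$ be the free skew field of rank $12$. There are $3\times3$ matrices $P_0,P_1,P_2$ of linear forms in $t_0,\dots,t_3$ with coefficients in $M$ such that $P_0P_1P_2=fI$, the coefficients generate $M$, and $P_0\mapsto P_1\mapsto P_2\mapsto P_0$ determines an automorphism $\sigma_f$ of $M$ of order three.
\end{introA}

To study the invariants of $\sigma_f$, we look at matrix solutions of the relations that they satisfy. The Albanese variety of the space of these solutions carries a bilinear form, which is induced by the universal derivation bimodule. We call this pair the \emph{Jacobian} of the skew field. For the function field of a curve it is the usual polarized Jacobian.

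\begin{introB}
The Jacobian of the skew field $M^{\sigma_f}$ is the principally polarized intermediate Jacobian of the cubic threefold $\{s^3=f\}\subset\PP^4$.
\end{introB}

The theorems of Clemens and Griffiths now apply.

\begin{introC}
For every smooth cubic surface $S=\{f=0\}$, the skew field $M^{\sigma_f}$ does not come from curves. In particular, it is not a coproduct of function fields of curves. Its isomorphism class determines $S$.
\end{introC}

Thus the skew subfields of index three in a single free skew field already reflect the whole moduli space of cubic surfaces. Similar actions exist for every finite group whose order is divisible by three (Corollary \ref{c:groups}).

The proofs rely on several ideas from algebraic geometry. The threefold $s^3=f$ was used by Allcock, Carlson and Toledo \cite{ACT} to study cubic surfaces. The correspondence between linear matrix roots of forms and Ulrich bundles goes back to \cite{VdB}; see also \cite{CKM}. Section \ref{sec:fact} is guided by the description of equivariant sheaves on a cyclic cover in terms of its branch divisor \cite{KP}, and by Schofield's reduction of vector bundles on the plane to tuples of matrices \cite{Sch}. The closest precedent for Proposition \ref{p:alb} is \cite{LLPZ}, where the intermediate Jacobian is shown to be the maximal rationally connected quotient of large moduli spaces of primitive class on a cubic threefold. The classes needed here are not primitive, and we treat them with the diagonal argument of Ellingsrud and Str\o mme \cite{ES}.

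\section{Preliminaries}\label{sec:prelim}

All algebras are unital $\C$-algebras, and all homomorphisms and derivations are $\C$-linear. We use the following facts about the free skew field $M=\rx{x_1,\dots,x_m}$ and its relatives; see \cite{Coh}, \cite[Section 2]{DV} and, for matrix sizes, \cite{DM}.

\begin{enumerate}[(a)]
\item Let $B\subset M$ be a finitely generated subalgebra. For all large $n$, evaluation at a general point of $\Mat_n(\C)^m$ is a well-defined homomorphism $B\to\Mat_n(\C)$.
\item A square matrix over $M$ is invertible if and only if its value at a general point of $\Mat_n(\C)^m$ is invertible for all large $n$.
\item Consider two homomorphisms from an algebra to skew fields, each with generating image. If they make the same square matrices invertible, then they differ by a unique isomorphism of the skew fields.
\item The skew field coproduct of skew fields is a universal localization of their free product. A finite coproduct of free skew fields is free.
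\end{enumerate}

Let $A$ be a subalgebra of an algebra $\Lambda$. A \emph{rational extension} of $A$ is a subalgebra of $\Lambda$ obtained from $A$ in finitely many steps, each of which adjoins the entries of the inverse of a square matrix. Homomorphisms and derivations of a rational extension are determined by their restrictions to $A$. We say that $A$ \emph{rationally generates} $\Lambda$ if $\Lambda$ is the union of the rational extensions of $A$. Two finitely generated subalgebras that rationally generate $\Lambda$ have a common rational extension: enlarge each so that it contains the other, and take the subalgebra generated by the two results.

A \emph{double derivation} of $A$ is a derivation $\omega:A\to A\otimes A$ for the outer bimodule structure. For an element $y$ of an $A$-bimodule, write $(a\otimes b)\#y=ayb$. A finitely generated algebra $A$ is \emph{formally smooth} if its universal derivation bimodule is projective \cite{CQ}. By the dual basis lemma, this holds if and only if there are double derivations $\omega_1,\dots,\omega_k$ such that every derivation from $A$ to a bimodule has the form
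\begin{equation}\label{e:generate}
a\mapsto \omega_1(a)\#y_1+\dots+\omega_k(a)\#y_k .
\end{equation}
In this case the variety $\Rep_n(A)$ of $A$-module structures on $\C^n$ is smooth \cite{KR}. The spaces
$$\cD_A(W,V)=\Der\big(A,\Hom_\C(W,V)\big)$$
form a vector bundle $\cD_A$ on $\Rep_n(A)\times\Rep_n(A)$, whose restriction to the diagonal is the tangent bundle. Elements of $\cD_A(W,V)$ are the same as block triangular module structures with diagonal blocks $V$ and $W$.

Finally, let $X$ be a smooth cubic hypersurface of dimension $d\in\{2,3\}$. A vector bundle $E$ on $X$ is \emph{Ulrich} if $E(-1),\dots,E(-d)$ have no cohomology. We refer to \cite{CH} for the following properties. Ulrich bundles are slope semistable, and being Ulrich is an open condition. If $E$ is Ulrich of rank $r$, then so is $E^\vee(2)$, and there is a presentation
\begin{equation}\label{e:pres}
\cO_X(-1)^{3r}\to\cO_X^{3r}\to E\to0 .
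\end{equation}
Let $E'$ be another Ulrich bundle. Tensoring \eqref{e:pres} with twists of the Ulrich bundle $E'^\vee(2)$ gives
\begin{equation}\label{e:vanish}
\begin{aligned}
\Ext^i(E'(-1),E)&=0\quad\text{for } i\ge1 &&\text{if } d=2,\\
\Ext^i(E',E)&=0\quad\text{for } i\ge2 &&\text{if } d=3.
\end{aligned}
\end{equation}

\section{Jacobians of skew fields}\label{sec:jac}

An infinite-dimensional skew field has no nonzero finite-dimensional modules, but its finitely generated subalgebras may have many. In this section we extract an invariant of the skew field from these modules, and determine it for skew fields that come from curves.

\subsection{Charts}

A \emph{chart} of an algebra $\Lambda$ is a homomorphism $A\to\Lambda$ such that $A$ is finitely generated and formally smooth, the image of $A$ rationally generates $\Lambda$, and every double derivation of $A$ extends to a double derivation of $\Lambda$.

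For example, let $\Lambda$ be a universal localization of a finitely generated formally smooth algebra $A$ at a set of square matrices. Then $A\to\Lambda$ is a chart. Indeed, a derivation $A\to\Lambda\otimes\Lambda$ amounts to a homomorphism into a square-zero extension of $\Lambda$, and this homomorphism inverts the given matrices.

\begin{lemma}\label{l:chart}
Let $A\to\Lambda$ be a chart.
\begin{enumerate}
\item Every rational extension $B$ of the image of $A$ is a chart. Restriction identifies $\Rep_n(B)$ with an open subset of $\Rep_n(A)$, and $\cD_B$ with the restriction of $\cD_A$.
\item $\Mat_e(A)\to\Mat_e(\Lambda)$ is a chart.
\item If a finite group $G$ acts compatibly on $A$ and $\Lambda$, then the map of skew group algebras $A\rtimes G\to\Lambda\rtimes G$ is a chart.
\end{enumerate}
\end{lemma}

\begin{proof}
Rational generation is clear in each case. It therefore suffices to find finitely many double derivations that satisfy \eqref{e:generate} and extend, because every other double derivation is then of the form \eqref{e:generate} and extends too. Choose $\omega_1,\dots,\omega_k$ for $A$, and extend them to $\Lambda$.

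(1) Since $\omega_i(\Phi^{-1})=-\Phi^{-1}\omega_i(\Phi)\Phi^{-1}$ for an invertible matrix $\Phi$, we have $\omega_i(B)\subseteq B\otimes B$. A derivation of $B$ agrees on $A$ with one of the form \eqref{e:generate}, and hence agrees with it on $B$. Thus $B$ is a chart, and $\Der(B,N)\to\Der(A,N)$ is bijective for every $B$-bimodule $N$. The morphism $\Rep_n(B)\to\Rep_n(A)$ is therefore \'etale. It is also injective, so it is an open immersion.

(2), (3) Inner derivations are obtained from $a\mapsto a\otimes1-1\otimes a$. After subtracting an inner derivation, we may assume that a given derivation vanishes on $\Mat_e(\C)$, respectively on $G$. Write its restriction to $A$ in the form \eqref{e:generate}. Averaging shows that $\omega_i$ may be replaced in this formula by
$$a\mapsto\sum_j e_{j1}\,\omega_i(a)\,e_{1j},\qquad\text{respectively}\qquad
a\mapsto\frac1{|G|}\sum_{g\in G}g^{-1}\omega_i(gag^{-1})\,g ,$$
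where the $e_{ij}$ are the matrix units. These maps extend to double derivations of $\Mat_e(\Lambda)$ and $\Lambda\rtimes G$ that vanish on $\Mat_e(\C)$ and $G$, respectively.
\end{proof}

\subsection{The Jacobian}

Let $A$ be finitely generated and formally smooth, and let $X$ be an irreducible component of $\Rep_n(A)$. Choose a smooth projective compactification $\overline X$, and write $\Alb(X)$ for its Albanese variety. Extend the line bundle $\det\cD_A$ from $X\times X$ to $\overline X\times\overline X$. The K\"unneth component of its first Chern class in $H^1(\overline X)\otimes H^1(\overline X)$ is a bilinear form $\lambda_X$ on $H_1(\Alb(X),\Z)$. We set
$$\bJ(X)=\big(\Alb(X),\lambda_X\big).$$
For every dense open $X^\circ\subseteq X$, the map $H^1(\overline X)\to H^1(X^\circ)$ is injective. Hence $\bJ(X)$ does not depend on the choices, and it can be computed on $X^\circ$. The definition makes sense for any finitely generated algebra, provided that $X$ is smooth and $\cD_A$ is a vector bundle on $X\times X$.

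It is often convenient to fix the action of a finite-dimensional semisimple subalgebra $\Sigma\subseteq A$. All modules in $X$ are isomorphic over $\Sigma$. Fix one of the resulting homomorphisms $\Sigma\to\Mat_n(\C)$, and call the set $X_\Sigma\subseteq X$ of modules extending it a \emph{slice}. Let $\cD_{A/\Sigma}\subseteq\cD_A$ consist of the derivations that vanish on $\Sigma$.

\begin{lemma}\label{l:slice}
The slice $X_\Sigma$ is smooth and irreducible, and $\Alb(X_\Sigma)=\Alb(X)$. The form $\lambda_X$ is obtained from the vector bundle $\cD_{A/\Sigma}$ on $X_\Sigma\times X_\Sigma$.
\end{lemma}

\begin{proof}
The centralizer $H$ of $\Sigma$ in $\GL_n$ is a product of general linear groups, and $X=\GL_n\times^HX_\Sigma$. This gives the first claim. A morphism from a connected linear group to an abelian variety is constant. Hence morphisms from $X$ and from $X_\Sigma$ to an abelian variety are invariant under $\GL_n$ and $H$, respectively, and correspond to each other by restriction. Finally, every derivation of $\Sigma$ is inner, so $\cD_A/\cD_{A/\Sigma}=\cD_\Sigma$. This bundle is trivial on $X_\Sigma\times X_\Sigma$.
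\end{proof}

Now let $L$ be a skew field in which every finitely generated subalgebra has a nonzero finite-dimensional module. By (a), skew subfields of free skew fields have this property. We say that $L$ \emph{has Jacobian} $\bJ$ if some $\Mat_e(L)$ has a chart $A$ such that $\bJ(X)\cong\bJ$ for all components $X$ of $\Rep_n(A)$ and all large $n$.

\begin{lemma}\label{l:unique}
Suppose that $L$ has Jacobian $\bJ$, and let $A'$ be any chart of any $\Mat_{e'}(L)$. For arbitrarily large $n$, the variety $\Rep_n(A')$ has a component $X$ with $\bJ(X)\cong\bJ$. In particular, the Jacobian of $L$ is unique up to isomorphism.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:slice} to $\Mat_e(\C)\subseteq\Mat_e(A')$. It shows that the components of $\Rep_{en}(\Mat_e(A'))$ correspond to those of $\Rep_n(A')$ and have the same invariants $\bJ$. The same holds for $A$. By Lemma \ref{l:chart}(2), we may thus assume that $A$ and $A'$ are charts of the same matrix algebra over $L$. Let $B$ be a common rational extension of their images. It has modules of arbitrarily large dimension $n$. By Lemma \ref{l:chart}(1), a component of $\Rep_n(B)$ is open both in a component for $A$ and in a component for $A'$, and all three have the same invariant.
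\end{proof}

When $\lambda_X$ or $-\lambda_X$ is the Riemann form of a principal polarization, we regard $\bJ(X)$ as a principally polarized abelian variety.

\subsection{Skew fields that come from curves}\label{ss:curves}

Let $\cK$ be the smallest class of algebras that contains the path algebras of finite quivers and the coordinate rings of smooth irreducible affine curves, and is closed under the following operations:
\begin{enumerate}[(i)]
\item finite direct products;
\item free products amalgamated over a finite-dimensional semisimple subalgebra;
\item passing from $A$ to $\Mat_e(A)$, and from $\Mat_e(A)$ to $A$;
\item universal localization at finitely many square matrices.
\end{enumerate}
These algebras are finitely generated and formally smooth \cite{CQ,LB}. A skew field $L$ \emph{comes from curves} if some $\Mat_e(L)$ is a universal localization of an algebra in $\cK$ at a set of square matrices. By (d), this includes finite coproducts of function fields of curves.

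\begin{proposition}\label{p:curves}
Let $A\in\cK$. For every component $X$ of $\Rep_n(A)$, the invariant $\bJ(X)$ is a product of principally polarized Jacobians of curves. Hence the same is true for the Jacobian of a skew field that comes from curves, whenever it has one.
\end{proposition}

\begin{proof}
For a path algebra, the slice with respect to the span of the vertices is an affine space.

Let $A$ be the coordinate ring of a curve $C$. Every module degenerates to a sum of points, so the smooth variety $\Rep_n(A)$ is connected. The general fibers of the support map to the $n$th symmetric power of $C$ are $\GL_n$-orbits, so $\Alb(X)$ is the Jacobian of $C$. Adding a fixed module of dimension $n-1$ gives a map $C\to X$ that induces an isomorphism of Albanese varieties. Up to summands pulled back from one factor, the pullback of $\cD_A$ to $C\times C$ is the dual of the ideal of the diagonal. Therefore $\pm\lambda_X$ is the intersection form.

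In (i), take slices with respect to the central idempotents, and in (ii), take slices with respect to the amalgamated subalgebra. The slice is then a product of components or slices for the factors, and $\cD_{A/\Sigma}$ is the corresponding direct sum. Thus $\bJ(X)$ is a product by Lemma \ref{l:slice}. Operation (iii) does not change the invariants, and (iv) replaces components with open subsets. The last assertion follows from Lemma \ref{l:unique}.
\end{proof}

Let $G$ be a finite group of automorphisms of a free skew field $M$. By \cite[Lemma 3.6]{DV}, the nontrivial elements of $G$ are outer, and $M$ has dimension $|G|$ over $M^G$. The algebra $M\rtimes G$ is therefore simple, and its action on $M$ gives
\begin{equation}\label{e:galois}
M\rtimes G\cong\Mat_{|G|}(M^G).
\end{equation}

\begin{example}
Let $p$ be a nonconstant polynomial with simple roots, and let $\phi$ be the involution $x\mapsto y^{-1}xy$, $y\mapsto y^{-1}p(x)$ of $\rx{x,y}$ from \cite[Section 5.1]{DV}. In terms of $s=y\phi$, the relations of the skew group algebra read $sx=xs$, $s^2=p(x)$ and $\phi^2=1$. So this algebra is a universal localization of the free product of $\C[\Z_2]$ and the coordinate ring of the curve $s^2=p(x)$. By \eqref{e:galois}, the invariants of $\phi$ come from curves, and their Jacobian is that of $s^2=p(x)$.
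\end{example}

\section{Linear factorizations of cubic surfaces}\label{sec:fact}

From here on, $S=\{f=0\}\subset\PP^3$ is a smooth cubic surface. We choose coordinates so that $t_0^3$ has coefficient $1$ in $f$. We write $H=-K_S$ for the hyperplane class, so that $E(1)=E(H)$.

We work with coefficients in an arbitrary algebra $B$. A \emph{$B$-sheaf} is a quasi-coherent sheaf with a right action of $B$. For $B=\Mat_n(\C)$, we identify $B$-sheaves with ordinary sheaves by Morita equivalence.

\subsection{Pencils and extensions}

A \emph{pencil} over $B$ is a matrix $P=t_0I+t_1b_1+t_2b_2+t_3b_3$ with $b_j\in\Mat_3(B)$. It defines an exact sequence on $\PP^3$,
$$0\to\cO(-1)\otimes B^3\xrightarrow{\ P\ }\cO\otimes B^3\to E_P\to0 .$$
The sheaf $E_P$ is flat over $B$, the twist $E_P(-1)$ has no cohomology, and $H^0(E_P)=B^3$. Isomorphisms $E_P\to E_{P'}$ are the matrices $g\in\GL_3(B)$ with $P'=gPg^{-1}$.

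A \emph{factorization} over $B$ is a triple of pencils with $P_0P_1P_2=fI$. Pencils are not zero divisors, so $(P_1,P_2,P_0)$ is then a factorization too, and each $E_{P_i}$ is a sheaf on $S$. Let $R_f$ be the algebra generated by the coefficients of three pencils subject to $P_0P_1P_2=fI$. Let $\sigma$ be its automorphism $P_i\mapsto P_{i+1}$. The points of $\Rep_n(R_f)$ are the factorizations by complex matrices of size $3n$.

Suppose that $E_P$ and $E_{P'}$ are sheaves on $S$, and consider an extension of $B$-sheaves on $S$,
\begin{equation}\label{e:ext}
0\to E_{P'}(-1)\to N\to E_P\to0 .
\end{equation}
The map $\cO\otimes B^3\to E_P$ lifts uniquely to $N$. Composing the lift with $P$ gives a map $\cO(-1)\otimes B^3\to E_{P'}(-1)$, that is, a matrix $T\in\Mat_3(B)$. We call $T$ the \emph{matrix of the extension}. Its formation commutes with change of $B$.

\begin{lemma}\label{l:ext}
If $T$ is invertible, then $P_0=P$ and $P_1=T^{-1}P'T$ are the first two terms of a unique factorization. Every factorization arises in this way from an extension with $T=I$.
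\end{lemma}

\begin{proof}
On $\PP^3$, the sheaf $N$ is the cokernel of $\left(\begin{smallmatrix}P&0\\-T&P'\end{smallmatrix}\right)$. If $T$ is invertible, eliminating the second set of generators shows that $N$ is the cokernel of the injective map $P_0P_1$. Since $f$ annihilates $N$, we have $fI=P_0P_1P_2$ for a unique linear matrix $P_2$. Comparing the coefficients of $t_0^3$ shows that $P_2$ is a pencil. Conversely, given a factorization, take for $N$ the cokernel of $P_0P_1$.
\end{proof}

\subsection{Sheaves attached to pairs}

Fix a contraction of six lines $S\to\PP^2$. Let $h$ be the pullback of the class of a line, and let $u,v,w$ be a basis of $H^0(\cO_S(h))$. For $x,y\in B$, define a $B$-sheaf $F_{x,y}$ on $S$ by
\begin{equation}\label{e:steiner}
0\to\cO_S(-2h)\otimes B\xrightarrow{\left(\begin{smallmatrix}u-xw\\ v-yw\end{smallmatrix}\right)}\cO_S(-h)\otimes B^2\to F_{x,y}\to0 .
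\end{equation}
The first entry of the column is monic in $u$. Hence the first map is injective and stays so after tensoring with any left $B$-module, which means that $F_{x,y}$ is flat over $B$.

\begin{lemma}\label{l:pairs}
Let $x,y,x',y'\in B$.
\begin{enumerate}
\item Homomorphisms $F_{x,y}\to F_{x',y'}$ correspond to elements $c\in B$ with $cx=x'c$ and $cy=y'c$.
\item Let $K\subseteq B$ be skew fields. If $F$ is a $K$-sheaf with $F\otimes_KB\cong F_{x,y}$, then $F\cong F_{\tilde x,\tilde y}$ for some $\tilde x,\tilde y\in K$.
\item If $B$ is a skew field and $xy\ne yx$, then $F_{x,y}(1)\cong E_P$ for a pencil $P$ over $B$.
\item The group $\Ext^1(F_{x,y},F_{x',y'}(-1))$ of extensions of $B$-sheaves on $S$ is identified with the set of $(\xi,\eta)\in B^2$ such that
\begin{equation}\label{e:sylvester}
x'\xi-\xi x+y'\eta-\eta y=0 .
\end{equation}
This identification is natural in $B$ and in both pairs.
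\end{enumerate}
\end{lemma}

\begin{proof}
(1), (2) The resolution \eqref{e:steiner} can be recovered from $F=F_{x,y}$. Its surjection is the evaluation map $\cO_S(-h)\otimes H^0(F(h))\to F$, and the kernel $F'$ of this map is $\cO_S(-2h)\otimes H^0(F'(2h))$. So homomorphisms lift uniquely to the resolutions, and comparing the coefficients of $u,v,w$ gives (1).

The functor $-\otimes_KB$ is faithfully exact and commutes with cohomology. In (2), the evaluation maps of $F$ therefore present it as the cokernel of a column of two linear forms in $u,v,w$ over $K$. The $2\times2$ matrix of coefficients of $u$ and $v$ is invertible over $B$, and hence over $K$. A change of basis turns it into the identity.

(3) The line bundles $\cO_S(-h)$ and $\cO_S(-2h)$ have no cohomology, so neither does $F_{x,y}$. By Serre duality, the cohomology of $F_{x,y}(-1)=F_{x,y}(K_S)$ is computed by the map
$$H^0(\cO_S(2h))^*\otimes B\to H^0(\cO_S(h))^*\otimes B^2,\qquad
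a\mapsto\big(a_{u\ell}-xa_{w\ell},\ a_{v\ell}-ya_{w\ell}\big)_{\ell=u,v,w}.$$
Eliminating all six coordinates of $a$ except $a_{ww}$ reduces this map to multiplication by $xy-yx$. Thus it is bijective.

Put $E=F_{x,y}(1)$, and let $q=(t_1:t_2:t_3):S\to\PP^2$, a finite morphism of degree three. The sheaves $q_*E(-1)$ and $q_*E(-2)$ have no cohomology. Beilinson's resolution of the diagonal of $\PP^2$ then gives $q_*E=\cO\otimes H^0(E)$. By Riemann--Roch, the dimension of $H^0(E)$ over $B$ is
$$2\chi(\cO_S(H-h))-\chi(\cO_S(H-2h))=0+3 .$$
Multiplication by $t_0$ on $q_*E$ is a $3\times3$ matrix of linear forms in $t_1,t_2,t_3$. Subtracting it from $t_0I$ gives $P$.

(4) Let $F'=F_{x',y'}(K_S)$. By \eqref{e:steiner} and Serre duality, $F'(h)$ and $F'(2h)$ have cohomology only in degree one, and
$$H^1(F'(h))=\{(a_u,a_v,a_w)\in B^3: a_u=x'a_w,\ a_v=y'a_w\}\cong B,\qquad H^1(F'(2h))=B .$$
Multiplication by $u,v,w$ maps the first group to the second by $x',y',1$, respectively. Applying $\Hom(-,F')$ to \eqref{e:steiner} identifies $\Ext^1(F_{x,y},F')$ with the kernel of $H^1(F'(h))^2\to H^1(F'(2h))$. This map is the left-hand side of \eqref{e:sylvester}.
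\end{proof}

Apply Lemma \ref{l:pairs}(3) to $B=\rx{x,y}$, and fix a pencil $P_{x,y}$ with an isomorphism
\begin{equation}\label{e:fixed}
E_{P_{x,y}}\cong F_{x,y}(1).
\end{equation}
Both sides are finitely presented, so these data are defined over a finitely generated subalgebra of $\rx{x,y}$. We can therefore evaluate them at any pair that freely generates a free skew subfield of a skew field. We can also evaluate them on a conjugation-invariant open set $O_n\subseteq\Mat_n(\C)^2$, which is nonempty for large $n$. Evaluation commutes with conjugation. Hence, under \eqref{e:fixed}, the isomorphism $c:F_{x,y}\to F_{cxc^{-1},cyc^{-1}}$ corresponds to the matrix $cI$.

Now let $x,y,y',\eta$ be free variables. For $\xi=1$, equation \eqref{e:sylvester} has the solution
$$x'=x+\eta y-y'\eta ,$$
and $x',y,y',\eta$ are again free generators. By Lemma \ref{l:pairs}(4) and \eqref{e:fixed}, the pair $(1,\eta)$ defines an extension \eqref{e:ext} with $P=P_{x,y}$ and $P'=P_{x',y'}$. Let
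$$\mathbf T\in\Mat_3\big(\rx{x,y,y',\eta}\big)$$
be its matrix. To see that $\mathbf T$ is invertible, we turn to complex matrices.

\subsection{Factorizations by complex matrices}

If a complex pencil $P$ of size $3n$ has $fE_P=0$, then $E_P$ is an Ulrich bundle of rank $n$ on $S$. Let $U_n$ be the variety of such pencils with $c_1(E_P)=nH$. Let $Z_n\subseteq\Rep_n(R_f)$ be the set of factorizations with all three terms in $U_n$. It is open, closed and $\sigma$-stable.

Points of $Z_n$ can be obtained from the smooth cubic threefold $Y=\{s^3=f\}\subset\PP^4$. The \emph{Clifford algebra} $C_f$ is generated by $a_0,\dots,a_3$ subject to $a(t)^3=f(t)$, where $a(t)=\sum_jt_ja_j$. Taking the cokernel of $s-a(t)$ is an exact equivalence from finite-dimensional $C_f$-modules to Ulrich bundles on $Y$ \cite{VdB,CKM}. Modules of dimension $3n$ correspond to bundles of rank $n$, and these exist for all $n\ge2$ \cite{LMS}. Given such a module, put
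\begin{equation}\label{e:clifford}
P_i=a_0^{\,i}\,a(t)\,a_0^{-i-1}\qquad(i=0,1,2).
\end{equation}
Since $a_0^3=1$, this is a factorization. Each $E_{P_i}$ is the restriction of the Ulrich bundle to $S=Y\cap\{s=0\}$. As $\operatorname{Pic}Y$ is generated by the hyperplane class, the factorization lies in $Z_n$.

\begin{proposition}\label{p:Zn}
For all large $n$, the variety $Z_n$ is smooth and irreducible of dimension $12n^2$. The matrix $\mathbf T$ is invertible, and general $n\times n$ values of the resulting factorization lie in $Z_n$.
\end{proposition}

\begin{proof}
We begin with $U_n$. The bundles $E_P$ with $P\in U_n$ have the same numerical class as the sheaves $F_{x,y}(1)$ with $(x,y)\in O_n$. For two of them, \eqref{e:steiner} and Riemann--Roch give
$$\chi(E',E)=-n^2,\qquad\chi(E'(-1),E)=2n^2 .$$
Let $C$ be a fiber of a conic bundle structure on $S$. Since $(K_S+C)\cdot H=-1$, semistability gives $\Ext^2(E,E(-C))=\Hom(E,E(K_S+C))^*=0$. By Walter's theorem \cite{Wal}, the torsion-free sheaves with this vanishing property, and with given rank and Chern classes, form a smooth irreducible stack. The variety $U_n$ parametrizes the sheaves in an open substack together with a basis of global sections. So it is smooth and irreducible of dimension $9n^2-\chi(E,E)=10n^2$.

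By Lemma \ref{l:pairs}(1), the fibers of the map
\begin{equation}\label{e:dominant}
O_n\times\GL_{3n}\to U_n,\qquad(x,y,g)\mapsto gP_{x,y}g^{-1}
\end{equation}
have dimension at most $n^2$. Its source has dimension $11n^2$, so it is dominant.

Next consider the projection $Z_n\to U_n$ onto $P_2$. The pencil $P_2$ determines the quadratic matrix $fP_2^{-1}$ and its cokernel $N$. Writing this matrix as a product of pencils $P_0P_1$ amounts to choosing an Ulrich quotient $N\to E_{P_0}$ that is bijective on global sections. The kernel is then $E_{P_1}(-1)$. Thus $Z_n$ is open in a relative Quot scheme over $U_n$. The obstruction space $\Ext^1_S(E_{P_1}(-1),E_{P_0})$ vanishes by \eqref{e:vanish}, so the projection is smooth of relative dimension $2n^2$. Hence $Z_n$ is smooth of pure dimension $12n^2$, and it is nonempty by \eqref{e:clifford}. By cyclic symmetry, every component of $Z_n$ dominates $U_n$ under each of the three projections.

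Let $W_n\subset\Mat_n(\C)^6$ be the set of solutions $(x,y,x',y',\xi,\eta)$ of \eqref{e:sylvester}. We claim that it is irreducible. All of its components have dimension at least $5n^2$. For fixed $(\xi,\eta)$, the equation is linear in the remaining variables. Its cokernel is dual to the space of matrices $z$ with $z\xi=\xi z=z\eta=\eta z=0$. This space has dimension $ab$, where
$$a=\dim(\ker\xi\cap\ker\eta),\qquad b=n-\dim(\operatorname{im}\xi+\operatorname{im}\eta).$$
The pairs $(\xi,\eta)$ with given $a$ and $b$ form a set of dimension at most
$$2(n-a)(n-b)+a(n-a)+b(n-b)\le2n^2-n(a+b).$$
If $ab>0$, then $n(a+b)>ab$, so this part of $W_n$ has dimension less than $5n^2$. The rest of $W_n$ is a vector bundle over a dense open set of pairs $(\xi,\eta)$. This proves the claim.

Let $W_n^\circ\subseteq W_n$ be the open set where $(x,y),(x',y')\in O_n$ and the matrix of the extension $(\xi,\eta)$ is invertible. Lemma \ref{l:ext}, followed by conjugation, gives a morphism
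$$W_n^\circ\times\GL_{3n}\to\Rep_n(R_f).$$
For a general point of any component of $Z_n$, both $P_0$ and $P_1$ lie in the image of \eqref{e:dominant}. By Lemmas \ref{l:ext} and \ref{l:pairs}(4), such a point lies in the image of the above morphism. Hence $W_n^\circ$ is nonempty. Its product with $\GL_{3n}$ is irreducible and $Z_n$ is open and closed, so the image is a dense subset of $Z_n$. In particular, $Z_n$ is irreducible.

Finally, $\xi$ is invertible at a general point of $W_n^\circ$, and conjugating $(x',y')$ makes it equal to $1$. So a general $n\times n$ value of $\mathbf T$ is invertible, and $\mathbf T$ is invertible by (b).
\end{proof}

\subsection{The automorphism}

We can now prove the first main result.

\begin{theorem}\label{t:free}
Let $M$ be the free skew field of rank $12$. There are $3\times3$ matrices $P_0,P_1,P_2$ of linear forms in $t_0,\dots,t_3$ with coefficients in $M$ such that $P_0P_1P_2=fI$, the coefficients generate $M$, and $P_0\mapsto P_1\mapsto P_2\mapsto P_0$ determines an automorphism $\sigma_f$ of $M$ of order three.
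\end{theorem}

\begin{proof}
Let $g$ be a $3\times3$ matrix with $g_{11}=1$ whose other eight entries are new variables. Let $M$ be the free skew field on these entries and $x,y,y',\eta$. By Lemma \ref{l:ext} and Proposition \ref{p:Zn},
$$P_0=gP_{x,y}\,g^{-1},\qquad P_1=g\,\mathbf T^{-1}P_{x',y'}\mathbf T\,g^{-1}$$
are the first two terms of a factorization over $M$. The matrices $g^{-1}$ and $\mathbf Tg^{-1}$ give isomorphisms
$$\alpha_0:E_{P_0}\to F_{x,y}(1),\qquad\alpha_1:E_{P_1}\to F_{x',y'}(1).$$
Under these isomorphisms, the extension defined by the cokernel of $P_0P_1$ has the class $(1,\eta)$.

Let $K\subseteq M$ be the skew subfield generated by the coefficients of the $P_i$. The sheaves $E_{P_0}$ and $E_{P_1}$ and the extension are defined over $K$. By Lemma \ref{l:pairs}(2), there are pairs in $K$ and isomorphisms over $K$,
$$\beta_0:E_{P_0}\to F_{\tilde x,\tilde y}(1),\qquad\beta_1:E_{P_1}\to F_{\tilde x',\tilde y'}(1).$$
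By Lemma \ref{l:pairs}(1), the maps $\beta_0\alpha_0^{-1}$ and $\beta_1\alpha_1^{-1}$ are given by nonzero $c,c'\in M$ with
$$(\tilde x,\tilde y)=c\,(x,y)\,c^{-1},\qquad(\tilde x',\tilde y')=c'(x',y')\,c'^{-1}.$$
In particular, \eqref{e:fixed} can be evaluated at $(\tilde x,\tilde y)$. It turns $\beta_0$ into an invertible matrix over $K$, and this matrix equals $cg^{-1}$. The top left entry of its inverse is $c^{-1}$. Hence $K$ contains $c$, the entries of $g$, and the elements $x,y$. With respect to $\beta_0$ and $\beta_1$, the extension has the class $(c'c^{-1},c'\eta c^{-1})$, which must lie in $K^2$. So $K$ contains $c'$ and $\eta$, and then also $y'$. This proves that $K=M$.

Let $\iota:R_f\to M$ be the homomorphism given by the factorization. For large $n$, it induces a rational map $\Mat_n(\C)^{12}\dashrightarrow Z_n$ by Proposition \ref{p:Zn}. The free generators of $M$ are rational expressions in $\iota(R_f)$, so this map is injective on a dense open set. Since $Z_n$ is irreducible of dimension $12n^2$, the map is dominant. By (b), a square matrix over $R_f$ therefore becomes invertible under $\iota$ if and only if it is invertible at a general point of $Z_n$ for all large $n$.

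This condition is invariant under $\sigma$. By (c), there is a unique automorphism $\sigma_f$ of $M$ with $\sigma_f\iota=\iota\sigma$, and uniqueness gives $\sigma_f^3=1$. The free variables $y$ and $y'$ are not conjugate, so $P_0\ne P_1$ by Lemma \ref{l:pairs}(1). Thus $\sigma_f\ne1$.
\end{proof}

\section{Invariant skew fields that do not come from curves}\label{sec:inv}

Recall that $Y=\{s^3=f\}$. Its odd cohomology is $H^3(Y,\Z)\cong\Z^{10}$. The intermediate Jacobian $J(Y)$ is an abelian fivefold with lattice $H^3(Y,\Z)$, principally polarized by the intersection form. We first find $J(Y)$ in the Clifford algebra $C_f$, and then transfer it to the invariants of $\sigma_f$.

\subsection{Modules over the Clifford algebra}

We need the following results on a smooth cubic threefold $Y$. Let $I_\ell$ be the ideal sheaf of a line on $Y$; it satisfies $\chi(I_\ell,I_\ell)=-1$.

\begin{enumerate}[(A)]
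\item For $r\ge2$, the moduli space of Ulrich bundles of rank $r$ is nonempty and irreducible \cite{LMS,FP}.
\item For $r=2$, the Abel--Jacobi map given by the second Chern class is birational from this moduli space to $J(Y)$ \cite{Dru,Bea}.
\item The Kuznetsov component of the derived category of $Y$ carries a Bridgeland stability condition whose central charge is injective on numerical classes, and the class $[I_\ell]$ is primitive. Semistable objects of the same phase have $\Ext^i=0$ for $i\ne0,1$ \cite{BLMS,PY}. Those of given class and phase form an algebraic stack with a proper good moduli space \cite{BLMNPS}. If $E$ is Ulrich of rank $r$, then $E(-1)$ is semistable of class $r[I_\ell]$ \cite{LMS,FP}.
\end{enumerate}

\begin{proposition}\label{p:alb}
For $r\ge4$, the variety $X=\Rep_{3r}(C_f)$ is smooth and irreducible, $\cD_{C_f}$ is a vector bundle on $X\times X$, and $\bJ(X)$ is the principally polarized variety $J(Y)$.
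\end{proposition}

\begin{proof}
The variety $X$ parametrizes Ulrich bundles of rank $r$ with a basis of global sections. It is smooth by \eqref{e:vanish}, and hence irreducible by (A). Let $\cU$ be the universal bundle on $X\times Y$. Extensions of Ulrich bundles are Ulrich, so for $V,W\in X$ there is an exact sequence
\begin{equation}\label{e:fourterm}
0\to\Hom(\cU_W,\cU_V)\to\Hom_\C(W,V)\to\cD_{C_f}(W,V)\to\Ext^1(\cU_W,\cU_V)\to0 .
\end{equation}
Since $\chi(\cU_W,\cU_V)=-r^2$, the space $\cD_{C_f}(W,V)$ has the constant dimension $10r^2$.

Let $\alpha:\Alb(X)\to J(Y)$ be induced by the Abel--Jacobi map of $c_2(\cU)$. Adding a fixed Ulrich bundle of rank $r-2$ to a variable one of rank two shifts $c_2$ by a constant. By (B), it follows that $\alpha$ has a section. To show that $\alpha$ is an isomorphism, it remains to prove that $\dim H^1(\overline X,\Q)\le10$.

The only K\"unneth component of $\ch(\cU)$ that has degree one on $X$ is a class
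$$\gamma\in H^1(X,\Q)\otimes H^3(Y,\Q).$$
It occurs in $\ch_2(\cU)$. Up to sign, it is the map that $\alpha$ induces on first homology. We will show that every class in $H^1(\overline X,\Q)$ is a contraction of $\gamma$ with a class in $H_3(Y,\Q)$.

By (C), the stack of semistable objects of class $r[I_\ell]$ is smooth of dimension $r^2$. Let $\mathfrak M$ be its component that contains the bundles $\cU_V(-1)$. A strictly semistable object is an extension of semistable objects of classes $r_1[I_\ell]$ and $r_2[I_\ell]$ with $r_1+r_2=r$. Such extensions form a stack of dimension $r_1^2+r_1r_2+r_2^2<r^2$. Therefore a general object is stable, and the good moduli space $\mathcal M$ of $\mathfrak M$ has dimension $r^2+1$.

There is a smooth irreducible projective variety $Q$ with a morphism $Q\to\mathfrak M$ such that $Q\to\mathcal M$ is surjective and generically finite. Indeed, by \cite{ER}, there is a birational morphism to $\mathfrak M$ from a $\mathbb G_m$-gerbe over a proper Deligne--Mumford stack. Cover the latter by a projective variety, split the gerbe on a Brauer--Severi scheme, take hyperplane sections, and resolve singularities. Let $\mathcal F$ be the resulting family of semistable objects over $Q$.

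Choose a dense open set $\mathcal M^\circ\subseteq\mathcal M$ that consists of stable objects of the form $\cU_V(-1)$, and over which $Q$ is finite \'etale. Let $X^\circ\subseteq X$ be its preimage. By (C), the complexes $\RHom(\mathcal F_q,\cU_V(-1))$ are computed on $Q\times X^\circ$ by a map of vector bundles $\mathcal E^0\to\mathcal E^1$ with $\operatorname{rk}\mathcal E^1-\operatorname{rk}\mathcal E^0=r^2$. A nonzero map from a semistable object to a stable one of the same class and phase is an isomorphism. Hence $\mathcal E^0\to\mathcal E^1$ fails to be injective precisely on
$$\Gamma=Q\times_{\mathcal M}X^\circ .$$
This variety is irreducible, finite \'etale over $X^\circ$, and of the expected codimension $r^2+1$. By the Porteous formula, a positive multiple of $[\Gamma]$ is a polynomial in the Chern classes of $\mathcal E^1-\mathcal E^0$. By Grothendieck--Riemann--Roch, $[\Gamma]$ thus lies in the tensor product of $H^*(Q,\Q)$ with the subring of $H^*(X^\circ,\Q)$ generated by the K\"unneth components of $\ch(\cU)$. The degree one part of this subring consists of the contractions of $\gamma$.

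Now let $\zeta\in H^1(\Alb(X),\Q)$. The Albanese map of $X^\circ$ is constant on $\GL_{3r}$-orbits, so it factors through $\mathcal M^\circ$. The induced rational map from $Q$ to $\Alb(X)$ is a morphism. Let $\zeta_Q$ and $\zeta_X$ be the pullbacks of $\zeta$ to $Q$ and $X^\circ$. They agree on $\Gamma$, so
$$\operatorname{pr}_{X^\circ*}\big(\zeta_Q\cdot[\Gamma]\big)=\deg(\Gamma/X^\circ)\,\zeta_X .$$
Therefore $\zeta_X$ is a contraction of $\gamma$. This proves that $\alpha$ is an isomorphism.

It remains to compute $\lambda_X$. On $X^\circ\times X^\circ$, the first term of \eqref{e:fourterm} vanishes unless $V\cong W$, which is a condition of codimension $r^2+1$. Away from this locus, the bundle with fibers $\Ext^1(\cU_W,\cU_V)$ is the quotient of $\cD_{C_f}$ by a trivial bundle. Hence $c_1(\cD_{C_f})$ is the negative of the first Chern class of the family $\RHom(\cU_W,\cU_V)$. By Grothendieck--Riemann--Roch, its component in $H^1\otimes H^1$ is $\pm\int_Y\gamma_1\gamma_2$, where $\gamma_1$ and $\gamma_2$ are the pullbacks of $\gamma$ from the two factors. So $\pm\lambda_X$ is the pullback under $\alpha$ of the intersection form on $H^3(Y,\Z)$.
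\end{proof}

\subsection{The Jacobian of the invariants}

The factorizations \eqref{e:clifford} are exactly those whose cyclic shift is conjugation by an operator $a_0$ with $a_0^3=1$. This links the Clifford algebra with the invariants of $\sigma_f$.

\begin{theorem}\label{t:jac}
The Jacobian of the skew field $M^{\sigma_f}$ is the principally polarized intermediate Jacobian of the cubic threefold $\{s^3=f\}\subset\PP^4$.
\end{theorem}

\begin{proof}
Let $G=\langle\sigma_f\rangle$. Choose a common rational extension $B_0\subset M$ of $\iota(R_f)$ and of the free algebra on the twelve generators. Let $B$ be generated by $B_0$, $\sigma_f(B_0)$ and $\sigma_f^2(B_0)$. All three are rational extensions of $\iota(R_f)$, so $B$ is a $G$-stable rational extension of $B_0$. By Lemma \ref{l:chart} and \eqref{e:galois}, $B$ is a chart of $M$, and $B\rtimes G$ is a chart of $\Mat_3(M^G)$.

Let $n$ be large. Then $\Rep_n(B)$ is a dense open subset of $\Mat_n(\C)^{12}$, and restriction along $\iota$ gives an injective morphism
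\begin{equation}\label{e:open}
\Rep_n(B)\to Z_n .
\end{equation}
Both varieties are smooth of dimension $12n^2$, so \eqref{e:open} is an open immersion by Zariski's main theorem.

Let $X'$ be a component of $\Rep_n(B\rtimes G)$. Consider its slice with respect to $\C[G]$, on which the generator of $G$ acts by a fixed matrix $\tau$. By injectivity of \eqref{e:open}, a $B$-module is compatible with $\tau$ if and only if its factorization satisfies
$$P_{i+1}=(I_3\otimes\tau)\,P_i\,(I_3\otimes\tau)^{-1}.$$
Factorizations with this property correspond to $C_f$-modules of dimension $3n$ with $a_0=I_3\otimes\tau$. In one direction we set $a(t)=P_0\,(I_3\otimes\tau)$, and in the other we use \eqref{e:clifford}. Thus the slice of $X'$ is an open subset of a slice of $X=\Rep_{3n}(C_f)$ with respect to the semisimple algebra $\C[a_0]$.

On this open subset, restriction gives a map of vector bundles
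$$\cD_{(B\rtimes G)/\C[G]}\to\cD_{C_f/\C[a_0]} .$$
The fibers at $(W,V)$ consist of the block triangular points, with diagonal blocks $V$ and $W$, in the corresponding slices of twice the size. A block triangular factorization degenerates under conjugation to $V\oplus W$. Hence it lies in the open conjugation-invariant set $\Rep_{2n}(B)\subseteq Z_{2n}$. The map of bundles is therefore bijective.

By Lemma \ref{l:slice}, we conclude that $\bJ(X')\cong\bJ(X)$. This is $J(Y)$ by Proposition \ref{p:alb}.
\end{proof}

\subsection{Consequences}

By \cite{CG}, the principally polarized intermediate Jacobian of a smooth cubic threefold is not a product of Jacobians of curves, and it determines the threefold.

\begin{corollary}\label{c:curves}
For every smooth cubic surface $S=\{f=0\}$, the skew field $M^{\sigma_f}$ does not come from curves. In particular, it is not a coproduct of function fields of curves. Its isomorphism class determines $S$.
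\end{corollary}

\begin{proof}
The first claim follows from Theorem \ref{t:jac} and Proposition \ref{p:curves}. The skew field $M^{\sigma_f}$ is finitely generated \cite[Theorem 3.3]{DV}, so a coproduct decomposition would have finitely many factors. This gives the second claim.

Suppose that $M^{\sigma_f}\cong M^{\sigma_{f'}}$. By Lemma \ref{l:unique} and Theorem \ref{t:jac}, the corresponding threefolds are isomorphic. So the forms $s^3-f$ and $s^3-f'$ are linearly equivalent. A nondegenerate cubic form decomposes uniquely into a direct sum of indecomposable forms \cite{Har}. We can thus cancel $s^3$, and $f$ is equivalent to $f'$.
\end{proof}

For a very general surface, the polarization is not needed. By \cite{ACT}, the Hodge structures $H^3(Y)$ fill an open subset of a complex $4$-ball. An alternating form that is of type $(1,1)$ for all of them is invariant under $\operatorname{SU}(4,1)$, and such a form is unique up to a scalar. For very general $f$, the variety $J(Y)$ therefore has only one principal polarization, and is not a product of Jacobians even as an unpolarized variety. In this case the first claim of Corollary \ref{c:curves} persists if $\cK$ is also closed under tensor algebras of finitely generated projective bimodules, another construction from \cite{CQ}. Indeed, this operation replaces $\Rep_n(A)$ with a vector bundle over it, which has the same Albanese variety.

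The phenomenon is not confined to cyclic groups.

\begin{corollary}\label{c:groups}
Let $G$ be a finite group whose order is divisible by three. For every smooth cubic surface $\{f=0\}$, there is a faithful action of $G$ on the free skew field of rank $4|G|$ whose invariants have Jacobian $J(Y)$. These invariants do not come from curves.
\end{corollary}

\begin{proof}
Identify a subgroup $G_0\subseteq G$ of order three with $\langle\sigma_f\rangle$, and let $B\subset M$ be as in the proof of Theorem \ref{t:jac}. Let $M'$ be the skew field coproduct of copies of $M$ indexed by $G/G_0$, and let $B'$ be the free product of the corresponding copies of $B$. Both carry the induced action of $G$, which is faithful. By (d), the skew field $M'$ is free of rank $12\,|G|/3$.

A double derivation of $B'$ has the form \eqref{e:generate} on each copy of $B$. Hence it extends to each copy of $M$, and then to $M'$ by (d). So $B'\to M'$ is a chart. By Lemma \ref{l:chart} and \eqref{e:galois},
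$$B'\rtimes G\cong(B\rtimes G_0)*_{\C[G_0]}\C[G]$$
is a chart of $\Mat_{|G|}(M'^G)$. As in the proof of Proposition \ref{p:curves}, the invariant $\bJ$ of each of its components is the product of the invariants of a component for $B\rtimes G_0$ and of a component for $\C[G]$. The former is $J(Y)$ in large dimensions, and the latter is zero.
\end{proof}

Our construction depends on the prime three, and we do not know whether the rank $12$ can be lowered. We close with three questions on the reach of the Jacobian.

\begin{question}
Let $G$ be a finite group of automorphisms of a free skew field $M$.
\begin{enumerate}[(a)]
\item Does $M^G$ come from curves if $|G|=2$, or if $M$ has rank two?
\item Which principally polarized abelian varieties occur as the Jacobian of some $M^G$?
\item Is $M^G$ free whenever its Jacobian is zero?
\end{enumerate}
\end{question}

\end{document}
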